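# Noisy matrix completion at the information-theoretic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe each entry of an $n\times n$ matrix with probability $p$, with sub-Gaussian noise of level $\sigma$. We prove that one convex program, followed by rank penalization, estimates every $\mu$-incoherent matrix of rank $r$ with Frobenius error $O(\sigma\sqrt{rn/p})$ and operator-norm error $O(\sigma\sqrt{n/p})$ from $O(\mu rn\log n)$ entries. The errors and the sample size are optimal up to absolute constants. Nothing is assumed about the condition number, the smallest singular value or the size of the entries. The result is a special case of an oracle inequality for matrices of arbitrary rank. The ordinary matrix Lasso attains the same bounds when no singular value is within a factor 2 of its regularization parameter. This gives the optimal dependence on rank and condition number left open by Chen, Chi, Fan, Ma and Yan.

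## 1. Introduction

Let $M=\sum_k s_ku_kv_k^T\in\mathbb R^{n_1\times n_2}$ be deterministic, with singular values $s_1\ge s_2\ge\cdots$. Put $n=n_1+n_2$ and $\ell=\lceil\log n\rceil$. Let $\delta_{ij}$ be independent Bernoulli($p$) variables. We observe
$$Y_{ij}=M_{ij}+E_{ij}\qquad\text{on }\ \Omega=\{(i,j):\delta_{ij}=1\}.$$
The $E_{ij}$ are i.i.d., centered and independent of $\Omega$, with $(\mathbb E|E_{ij}|^b)^{1/b}\le\sigma\sqrt b$ for $b\ge2$. The map $P_\Omega$ sets the entries outside $\Omega$ to zero. We write $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_{S_q}$ and $\|\cdot\|_{\max}$ for the operator, Frobenius, Schatten and entrywise maximum norms.

A matrix of rank $r\ge1$ is *$\mu$-incoherent* if $\sum_{k\le r}u_k(i)^2\le\mu r/n_1$ and $\sum_{k\le r}v_k(j)^2\le\mu r/n_2$ for all $i,j$. Its condition number is $\kappa=s_1/s_r$.

### 1.1 Previous results

Consider square matrices. No method can improve on the Frobenius error $\sigma\sqrt{rn/p}$, and order $\mu rn\log n$ entries are needed even without noise [CT, H]. The question is whether a tractable estimator attains both limits.

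**Bounded entries.** Klopp's rank-penalized estimator [K1] and the estimator of Koltchinskii, Lounici and Tsybakov [KLT] have error of order $\max(\sigma,\|M\|_{\max})\sqrt{rn\log n/p}$. See also [NW]. For related estimators the logarithm was removed in [K2, LW]. These results do not need incoherence, but their bounds do not vanish with the noise.

**Error proportional to the noise.** Candès and Plan [CP] proved a bound of order $\sigma n^{3/2}$ for convex relaxation. Keshavan, Montanari and Oh [KMO] obtained $\kappa^2\sigma\sqrt{rn/p}$ for a nonconvex method, with a sample size quadratic in $r$ and polynomial in $\kappa$. The algorithms of [HW, KLLST] depend only weakly on $\kappa$ but pay extra powers of $r$.

The best result I know for the matrix Lasso is that of Chen, Chi, Fan, Ma and Yan [CCFMY]. They assume
$$n^2p\gtrsim\kappa^4\mu^2r^2n\log^3n,\qquad s_r\gtrsim\sqrt{\kappa^4\mu r\log n}\;\sigma\sqrt{n/p},$$
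and bound the Frobenius error by $C\kappa(\|M\|_F/s_r)\,\sigma\sqrt{n/p}$. They leave open the dependence on $r$ and $\kappa$, and the case of approximately low rank.

**No noise.** After the work of Chen [C] and Ding and Chen [DC], exact recovery from $O(\mu rn\log n)$ entries was recently proved by Hariri [H] and in [O]. The latter paper names noisy observations as a next step.

### 1.2 New results

For $\lambda>0$ define the *leverage of $M$ at scale $\lambda$* by
$$\nu(\lambda)=\max\Big\{\frac1n,\ \max_i\sum_k\min\Big(1,\frac{s_k}\lambda\Big)u_k(i)^2,\ \max_j\sum_k\min\Big(1,\frac{s_k}\lambda\Big)v_k(j)^2\Big\}.$$
If $M$ is $\mu$-incoherent of rank $r$, then $\nu(\lambda)\le\mu r/\min(n_1,n_2)$ for every $\lambda$. Small singular values are discounted, so $\nu(\lambda)$ can also be small when $M$ has full rank.

For a symmetric random variable $\omega$ with $|\omega|\le1/4$, let
$$f(x)=\operatorname{sign}(x)\,\mathbb E\big(|x|-\lambda(1+\omega)\big)_+,\qquad \rho(t)=\int_0^t\big(f^{-1}(y)-y\big)\,dy\quad(t\ge0).$$
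The integrand is nondecreasing, with values in $[3\lambda/4,\lambda]$. We consider the convex program
$$\min_X\ \frac1{2p}\|P_\Omega(X-Y)\|_F^2+\sum_k\rho(s_k(X))\tag{1}$$
for two choices of $\omega$.

- The **Lasso** has $\omega=0$. Its penalty is $\lambda\|X\|_{S_1}$.
- The **smoothed Lasso** has $\omega=\frac1{20}\sum_{j\ge1}j^{-5/4}\omega_j$, with $\omega_j$ independent and uniform on $[-1,1]$. Its penalty is a fixed deterministic function.

Below, $C_*$ is a sufficiently large absolute constant.

**Theorem 1.** *Let $M$ be any matrix, let $\tau>0$, and put $\lambda=\tau\sqrt\ell$. Suppose that*
$$\tau\ge C_*\sigma\sqrt{n/p},\qquad p\ge C_*\nu(\lambda)\log n.$$
*With probability at least $1-n^{-10}$, the smoothed Lasso has a unique minimizer $\hat X$, and the matrix $\hat Y=\hat X+p^{-1}P_\Omega(Y-\hat X)$ satisfies*
$$\|\hat Y-M\|\le\tau/4.$$
*Let $\hat M$ be obtained from $\hat Y$ by deleting the singular values that are at most $\tau$, so that $\hat M$ minimizes $\|A-\hat Y\|_F^2+\tau^2\operatorname{rank}A$. On the same event,*
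$$\operatorname{rank}\hat M\le\#\{k:s_k>\tau/2\},\qquad\|\hat M-M\|\le2\tau,$$
$$\|\hat M-M\|_F^2\le64\min_A\big\{\|A-M\|_F^2+\tau^2\operatorname{rank}A\big\}.$$

The estimator of [K1] corresponds to this construction with $\hat X$ replaced by $0$. Recentering at $\hat X$ removes the size of the signal from the error.

**Corollary 2.** *Let $M$ be $\mu$-incoherent of rank $r$, let $\sigma>0$, and take $\tau=C_*\sigma\sqrt{n/p}$. Suppose that*
$$n_1n_2p\ge C_*\mu r\max(n_1,n_2)\log n.$$
*Then, with probability at least $1-n^{-10}$, we have $\operatorname{rank}\hat M\le r$ and*
$$\|\hat M-M\|_{S_q}\le4C_*\,\sigma r^{1/q}\sqrt{n/p}\qquad\text{for all }1\le q\le\infty.$$

This follows because $\hat M-M$ has rank at most $2r$ and norm at most $2\tau$. The estimator uses $\sigma$ and $p$, but not $r$ or $\mu$. Section 6 gives a matching lower bound for $2\le q\le\infty$.

**Theorem 3.** *Let $\lambda>0$, and suppose that $M$ has no singular value in $(\lambda/2,2\lambda)$ and that*
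$$\lambda\ge C_*\sigma\sqrt{n/p},\qquad p\ge C_*\nu(\lambda)\log n.$$
*With probability at least $1-n^{-10}$, the Lasso has a unique minimizer $\hat X$. Its rank is exactly $\#\{k:s_k\ge2\lambda\}$, and*
$$\|\hat X-M\|\le2\lambda,\qquad\|\hat X-M\|_F^2\le64\sum_k\min(s_k^2,\lambda^2),\qquad\|\hat X-M\|_{\max}\le3\lambda\,\nu(\lambda)\,\ell.$$

For incoherent square matrices, the results compare as follows, up to constants.

| | Sample size | Condition on $s_r$ | Frobenius error |
|---|---|---|---|
| [CCFMY] | $\kappa^4\mu^2r^2n\log^3n$ | $s_r\gtrsim\sqrt{\kappa^4\mu r\log n}\,\sigma\sqrt{n/p}$ | up to $\kappa^2\sigma\sqrt{rn/p}$ |
| Theorem 3 | $\mu rn\log n$ | $s_r\gtrsim\sigma\sqrt{n/p}$ | $\sigma\sqrt{rn/p}$ |
| Corollary 2 | $\mu rn\log n$ | none | $\sigma\sqrt{rn/p}$ |

I do not know whether the gap condition in Theorem 3 can be dropped for the unsmoothed Lasso, and I do not claim that the entrywise bound is optimal. The proofs use that the sampling is uniform and the noise identically distributed.

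### 1.3 Method and credit

Without noise it suffices to exhibit a dual certificate, which can be built from a linear Neumann series. With noise we analyze the minimizer itself. It solves a nonlinear fixed-point equation, the one underlying Soft-Impute [MHT]. We expand the solution in tree-shaped polynomials in the mask and the noise. The main new tool, Proposition 6, bounds all these polynomials up to degree of order $\log n$ with no logarithmic loss.

Trace moments were used for matrix completion in [CT]. The first part of Lemma 5 is a version of Hariri's cycle estimate [H, Appendix A], whose tensor construction he credits to Albar, Junge and Zhao. Counting by comparison with a random matrix of logarithmic size is an idea of Bandeira and van Handel [BvH]. Passing from an approximate solution to the convex minimizer follows the strategy of [CCFMY]. A debiasing step like $\hat X\mapsto\hat Y$ appears in [CFMY].

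## 2. Reduction to a fixed-point equation

The letter $C$ denotes absolute constants that may change from line to line. By rescaling, we treat the two theorems together.

- **Case L** is the Lasso with $\lambda=1$, under the gap condition.
- **Case S** is the smoothed Lasso with $\tau=1$ and $\lambda=\sqrt\ell$.

Write $\nu=\nu(\lambda)$. In both cases $1\le\lambda\le\sqrt\ell$ and
$$\sigma\sqrt{n/p}\le\eta,\qquad\nu\ell/p\le\eta^2,\tag{2}$$
where $\eta$ is an absolute constant that we may take as small as we wish. The constants $C$ do not depend on $\eta$. Since $\nu\ge1/n$, we have $1/p\le n$ and $n\ge\eta^{-2}$.

Put $g(x)=x-f(x)$ and $\varphi(x)=\min(1,|x|/\lambda)$. The functions $f$ and $g$ are odd and nondecreasing, and
$$f=0\text{ on }[-\tfrac{3\lambda}4,\tfrac{3\lambda}4],\qquad|g|\le\lambda\varphi,\qquad f(x)\ne0\Rightarrow|g(x)|\ge\tfrac{3\lambda}4.\tag{3}$$

By the definition of $\rho$, the proximal map of $t\mapsto\rho(|t|)$ is $f$. By the standard calculus of unitarily invariant functions [L], the penalty in (1) is convex and its proximal map applies $f$ to the singular values. Minimizers exist by coercivity, and each satisfies
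$$\hat X=f\big(\hat X+p^{-1}P_\Omega(Y-\hat X)\big).$$

In Sections 3–5 we identify a rectangular matrix $X$ with the symmetric $n\times n$ matrix $\left(\begin{smallmatrix}0&X\\X^T&0\end{smallmatrix}\right)$. This preserves the operator and maximum norms. Applying an odd function to the singular values becomes ordinary functional calculus.

Let $\xi$ and $N$ be the symmetric matrices associated with $(\delta_{ij}/p-1)$ and $(\delta_{ij}E_{ij}/p)$. Write $\circ$ for the entrywise product. The optimality condition becomes
$$\hat X=f(M+\hat W),\qquad\hat W:=\hat Y-M=N-\xi\circ(\hat X-M).\tag{4}$$

**Proposition 4.** *In both cases, with probability at least $1-n^{-10}$, the minimizer is unique, $\|\hat W\|\le1/4$, and $\|\hat X-M\|_{\max}\le3\nu\ell$.*

*Proof of Theorems 1 and 3, given Proposition 4.* View the matrices as rectangular. In either theorem the estimator, call it $A$, is obtained by hard or soft thresholding of $M+\hat W$ at level 1. Hence $\|A-M\|\le5/4$.

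Let $k=\#\{j:s_j>1/2\}$. Weyl's inequality gives $\operatorname{rank}A\le k$, with equality under the gap condition. If $M_k$ is the rank-$k$ truncation of $M$, then $A-M_k$ has rank at most $2k$ and norm at most 2. Therefore
$$\|A-M\|_F^2\le16k+2\sum_{j>k}s_j^2\le64\sum_j\min(s_j^2,1).$$
By the Eckart–Young theorem, the last sum equals $\min_B\{\|B-M\|_F^2+\operatorname{rank}B\}$. ∎

## 3. A moment inequality for tree polynomials

### 3.1 Flat matrices

A *frame* is a complex matrix with $n$ rows and operator norm at most 1, each of whose rows has Euclidean norm at most $\sqrt\nu$. A deterministic $n\times n$ matrix is *flat* if it equals $AB^*$ for two frames $A,B$.

Flat matrices have norm at most 1 and entries of modulus at most $\nu$. Their adjoints, transposes and products are flat. The matrices $\nu e_ie_j^T$ and $J_n/n$ are flat, where $J_n$ is the all-ones matrix.

Put $\Phi=\varphi(M)$. By the definition of $\nu$, the matrix $\Phi^{1/2}$ is a frame. Writing $h(M)=\Phi^{1/2}(h/\varphi)(M)\Phi^{1/2}$, with $0/0=0$, we see that
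$$|h|\le\varphi\text{ on the spectrum of }M\quad\Longrightarrow\quad h(M)\text{ is flat}.\tag{5}$$
This holds however large $M$ is, which is why the condition number will not appear.

**Lemma 5.** *Consider a multigraph with $v$ vertices, $k$ edges and $t$ components, in which every degree is even. Loops and isolated vertices are allowed. Give each edge $e$ an orientation $(x,y)$ and a flat matrix $K_e$. Give each vertex $x$ a set $I_x\subset[n]$. Then*
$$\Big|\sum_{i\in\prod_xI_x}\ \prod_{e=(x,y)}K_e(i_x,i_y)\Big|\le(n\nu)^t\nu^{k-v}.$$
*If $v\nu\le1$, the sum restricted to injective labelings $i$ obeys the same bound multiplied by $2^v$.*

*Proof.* The unrestricted sum factors over components, and an isolated vertex contributes at most $n$. So assume that the graph is connected and $k\ge1$. Take an Euler circuit $x_0,\dots,x_k=x_0$. Write the entry on its $s$-th edge as $a_s(i_{x_{s-1}})^Tb_s(i_{x_s})$, where $a_s(j)$ and $b_s(j)$ are the $j$-th rows of two frames, viewed as column vectors.

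Fix the label $i$ of $x_0$. The summand is
$$a_1(i)^T\,T_1(i_{x_1})\cdots T_{k-1}(i_{x_{k-1}})\,b_k(i),\qquad T_s(j)=b_s(j)a_{s+1}(j)^T.$$
With sums over any set of labels $j$, the frame conditions give
$$\|T_s(j)\|\le\nu,\quad\Big\|\sum_jT_s(j)\Big\|\le1,\quad\Big\|\sum_jT_s(j)T_s(j)^*\Big\|\le\nu,\quad\Big\|\sum_jT_s(j)^*T_s(j)\Big\|\le\nu.$$

If a vertex $x\ne x_0$ is visited once, sum over its label directly, at cost 1. If it is visited $d\ge2$ times, give it its own tensor factor $\mathbb C^{n+1}$, with basis $e_0,\dots,e_n$. At its first, intermediate and last visits use, respectively,
$$\sum_{j\in I_x}T_s(j)\otimes e_0e_j^T,\qquad\sum_{j\in I_x}T_s(j)\otimes e_je_j^T,\qquad\sum_{j\in I_x}T_s(j)\otimes e_je_0^T,$$
acting as the identity on the other auxiliary factors. These operators have norms at most $\sqrt\nu$, $\nu$ and $\sqrt\nu$.

Compressing the resulting product to $e_0$ in every auxiliary factor gives exactly the sum of $T_1\cdots T_{k-1}$ over the labels. Thus a vertex $x\ne x_0$ of degree $2d$ costs $\nu^{d-1}$. If $x_0$ has degree $2d$, it costs $\nu^d$, including the two end vectors. The total is $\nu^{k-v+1}$. Summing over $i$ proves the first claim.

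By Möbius inversion, the injective sum is a combination of the unrestricted sums for the quotient graphs by vertex partitions $\pi$, with coefficients of modulus $\prod_{B\in\pi}(|B|-1)!$. Each quotient has even degrees and at most $t$ components, and $n\nu\ge1$. The extra factor is therefore at most
$$\sum_\pi\nu^{v-|\pi|}\prod_{B\in\pi}(|B|-1)!=\prod_{j=0}^{v-1}(1+j\nu)\le2^v.\qquad∎$$

### 3.2 Trees and chains

We define two kinds of expressions recursively. A *chain* is a nonempty matrix product of flat matrices and trees. Its *weight* is the sum of the weights of its tree factors. It is *anchored* if at least one of its factors is flat. A *tree* is one of the following:

- $N$, of weight 1;
- $\sqrt\ell\,\xi\circ K$ with $K$ flat, of weight 1, called a *boosted leaf*;
- $\xi\circ Z$ with $Z$ an anchored chain of weight $m\ge1$, of weight $m+1$.

Both classes are closed under adjoints.

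**Proposition 6.** *Assume (2). Let $Z_1,\dots,Z_q$ be chains of positive weights, with total weight $m\le6\ell$. If $h$ of them are anchored, then*
$$\Big|\mathbb E\sum_{i=1}^n\prod_{s=1}^q(Z_s)_{ii}\Big|\le n\,(C\eta)^m(\nu\ell)^h.$$

*Proof.* Merge adjacent flat factors at all levels. Let $a$, $b$ and $k$ be the total numbers of occurrences of $\xi$, of $N$ and of flat matrices. Let $u$ be the number of boosted leaves. Then $m=a+b$.

The expression contains $m$ trees and $q+a$ chains. Each chain has at most one more flat factor than tree factors. Hence $k\le m+q+a$, and $b+k\le3m$. Put $L=36\ell$. Then $b+k\le L/2$ and $L\nu/p\le36\eta^2\le1$.

**Step 1: the graph.** Expand all products into entries, with one vertex for each summation index. A chain becomes a path of *flat edges* and *noise edges*. The operation $Z\mapsto\xi\circ Z$ adds a *chord* joining the endpoints of the path of $Z$. Finally, the endpoints of all of $Z_1,\dots,Z_q$ are identified.

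The flat and noise edges form a closed walk through all vertices, so there are at most $b+k$ vertices. Call noise edges and chords *random edges*. We claim that
$$\text{the graph of random edges has at most }1+k-a-h\text{ components.}\tag{6}$$

We prove by induction that, in a tree with $k'$ flat edges and $a'$ chords, the endpoints are joined by a random edge and at most $k'-a'$ components miss the endpoints. This is clear for $N$.

Now consider a chain with $j$ flat factors, containing $k'$ flat edges and $a'$ chords in total. Join its endpoints, by a new chord or by identification. The endpoints of its factors then lie in at most $\max(j,1)$ components. By induction its tree factors contribute at most $k'-j-a'$ further components. So at most $k'-a'-\mathbf 1_{j\ge1}$ components miss the endpoints of the chain.

Inside a tree the chain is anchored, and the term $-1$ pays for the new chord. This completes the induction. The same count applied to $Z_1,\dots,Z_q$ gives (6).

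**Step 2: one pattern of labels.** Group the labelings according to the partition $\pi$ of the vertices into classes of equal labels. Let $v$ be the number of classes. The random edges joining a given unordered pair of classes form a *bundle*. Let $c$ be the number of nonempty bundles.

Decide for each class whether its label is a row index or a column index of the original rectangular matrix. There are $2^v$ choices. Once this is fixed, the expectation of the product of the random edges is the same for all injective labelings of the classes, and it factors over bundles.

A bundle with $a'$ chords and $b'$ noise edges contributes zero if $b'=1$ or $(a',b')=(1,0)$. Call $\pi$ *admissible* if it has no such bundle. Any other bundle contributes at most $p^{1-a'-b'}\sigma^{b'}(b')^{b'/2}$ in modulus, where $0^0=1$. For $b'=0$ this follows from $|\xi_{ij}|\le1/p$ and $\mathbb E\xi_{ij}^2\le1/p$. For $b'\ge2$ it follows because the product vanishes unless the entry is observed. So the expectation has modulus at most
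$$p^{c-a-b}\sigma^b\,G(\pi),\qquad G(\pi)=\prod_{\text{bundles}}(b')^{b'/2}.\tag{7}$$

It remains to sum the product of the flat edges over injective labelings. In the quotient graph, delete the chords. In each bundle, delete the noise edges if their number is even, and replace them by a single edge carrying $J_n/n$ if it is odd.

Let $o$ and $o'$ count the bundles with an odd number, and with a positive even number, of noise edges. All degrees remain even, and there are at most $1+o'$ components. Admissibility gives $o+o'\le b/2$. By Lemma 5, the sum has modulus at most
$$n^o\,2^v(n\nu)^{1+o'}\nu^{k+o-v}\le2^v(n\nu)^{1+b/2}\nu^{k-v}.\tag{8}$$

Set
$$\alpha=a+b/2-c,\qquad\gamma=1+k-a+c-v.$$
Every bundle has at least two edges, so $\alpha\ge a/2$. By (6), $v\le c+1+k-a-h$, so $\gamma\ge h$. By (2), (7) and (8), the pattern $\pi$ contributes at most
$$4^v\ell^{u/2}G(\pi)\,n\,\eta^b(\nu/p)^\alpha\nu^\gamma.$$
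Since $\alpha+\gamma=1+k+b/2-v$ and $L\nu\le L\nu/p\le36\eta^2\le1$, we have
$$(\nu/p)^\alpha\nu^\gamma\le(6\eta)^a(L\nu)^h\,L^{v-1-k-b/2}.$$
Also $v\le3m$ and $h\le m$. It therefore suffices to prove
$$\sum_{\pi\text{ admissible}}\ell^{u/2}G(\pi)\,L^{v(\pi)-1-k-b/2}\le C^m.\tag{9}$$

**Step 3: counting patterns in dimension $L$.** Let $\xi'$ be a symmetric $L\times L$ matrix whose entries on and above the diagonal are independent, equal to $2$ with probability $1/3$ and to $-1$ otherwise. These entries are centered, and their moments of every order at least 2 are at least 1. Let $N'_{ij}=\xi'_{ij}|z_{ij}|$, where $z$ is an independent symmetric matrix of standard Gaussians.

In each $Z_s$, replace $\xi$ by $\xi'$, $N$ by $N'/\sqrt L$, and every flat matrix by $J_L/L$. Call the result $Z_s'$, and put
$$S=\frac1L\sum_{i=1}^L\prod_s(Z'_s)_{ii}.$$
Every term in the expansion of $\mathbb ES$ is nonnegative. A pattern has at least $(L/2)^v$ labelings. If it is admissible, the product of the entries of $\xi'$ and $N'$ has expectation at least $C^{-b}G(\pi)$. Hence the left side of (9) is at most $C^m\mathbb ES$.

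Let $\Theta=\max(2,\|\xi'\|/\sqrt L,\|N'\|/\sqrt L)$. After the substitution, a tree of weight $j$ has norm at most $\Theta^j$. This is clear for $N'/\sqrt L$, and a boosted leaf has norm $\sqrt\ell\,\|\xi'\|/L\le\Theta$. An anchored chain $Z'$ now has rank at most one, so
$$\|\xi'\circ Z'\|\le\|\xi'\circ Z'\|_F\le2\|Z'\|_F=2\|Z'\|,$$
which gives the inductive step. Thus $|S|\le\Theta^m$.

A symmetric $L\times L$ matrix with independent, centered, uniformly sub-Gaussian entries has norm at most $C(\sqrt L+t)$ with probability at least $1-4e^{-t^2}$ [V, Corollary 4.4.8]. Since $m\le L$, this gives $\mathbb E\Theta^m\le C^m$, and (9) follows. ∎

### 3.3 Consequences

A *mixture of mass at most $w$* is an integral of expressions against a deterministic complex measure of total variation at most $w$. Masses add under sums and multiply under products.

For a real $n\times n$ matrix $X$ and a pair $z=(A_1,A_2)$ of real $n\times n$ matrices, put
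$$\mathcal B_Xz=XA_1+A_2X^T,\qquad\|z\|^2=\|A_1\|_F^2+\|A_2\|_F^2.$$

**Corollary 7.** *Let $X$ be a mixture of chains of weight $m$, of mass at most $w$.*

1. *If $1\le m\le3\ell$, then $\|X\|\le w(C\eta)^m$ with probability at least $1-n^{-20}$.*
2. *If $1\le m\le\ell$ and the chains are anchored, then $\|X\|_{\max}\le w(C\eta)^m\nu\ell$ with probability at least $1-n^{-20}$.*
3. *If $0\le m\le\ell$, the chains are anchored and $X$ is real, then with probability at least $1-n^{-18}$,*
$$|\langle\mathcal B_Xz,\ \xi\circ\mathcal B_Xz\rangle|\le w^2(C\eta)^{2m+1}\|z\|^2\qquad\text{for all }z.$$

*Proof.* (1) Let $q=\lceil\ell/m\rceil$, so that $\ell\le qm\le3\ell$. The matrix $(XX^*)^q$ is a mixture of chains of weight $2qm$. Proposition 6, applied to the trace of each, gives $\mathbb E\|X\|^{2q}\le n\,w^{2q}(C\eta)^{2qm}$. Apply Markov's inequality and enlarge $C$.

(2) Write an anchored chain as $Z=Z_1AB^*Z_2^*$, where $A,B$ are frames and each $Z_s$ is a chain or the identity. Then
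$$|Z_{ij}|^2\le(Z_1AA^*Z_1^*)_{ii}\,(Z_2BB^*Z_2^*)_{jj}.$$
Both matrices on the right are positive semidefinite anchored chains. With the same $q$, apply Proposition 6 to $q$ copies of each. If one of them has weight zero, use instead that its entries are at most $\nu$. Cauchy–Schwarz gives $\mathbb E|Z_{ij}|^q\le n(C\eta)^{qm}(\nu\ell)^q$. Minkowski's inequality, Markov's inequality and a union bound over $(i,j)$ finish the proof.

(3) Let $\Xi A=\xi\circ A$ and $\mathcal T=\Xi\mathcal B_X\mathcal B_X^*$. Then
$$\mathcal TA=\xi\circ(XX^TA+AXX^T).$$
Take $q=\lceil\ell/(2m+1)\rceil$. Each matrix $\mathcal T^q(\nu e_ie_j^T)$ is a mixture of trees of weight $q(2m+1)\in[\ell,3\ell]$, of mass at most $(2w^2)^q$. Apply part 1 to these $n^2$ matrices. Since $1/\nu\le n$, the norm of $\mathcal T^q$ on the Frobenius space is at most
$$n^{5/2}\big(2w^2(C\eta)^{2m+1}\big)^q.$$
As $n^{1/q}\le e^{2m+1}$, the spectral radius of $\mathcal T$ is at most $w^2(C\eta)^{2m+1}$. This radius equals the norm of the self-adjoint operator $\mathcal B_X^*\Xi\mathcal B_X$. ∎

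## 4. Expanding the thresholding map

**Lemma 8.** *There is an absolute constant $C_0\ge2$ such that, in both cases, there are deterministic $k$-linear maps $F_k$, $1\le k\le\ell$, with the following properties.*

*(a) $F_k(W_1,\dots,W_k)$ is a mixture, of mass at most $C_0^k$, of products $K_0W_1K_1\cdots W_kK_k$. Each $K_j$ is flat or the identity, and at least one is flat.*

*(b) For real symmetric $W$ with $\|W\|\le1/4$,*
$$\Big\|f(M+W)-M+g(M)-\sum_{k=1}^\ell F_k(W,\dots,W)\Big\|\le(C_0\|W\|)^{\ell+1}.$$

*Proof.* We have $f(M+W)-M=W-g(M+W)$. In each case we will expand $g(M+W)$, with a remainder as in (b), into terms $G_k^M$ that are integrals of products
$$h_0(M)\,W\,h_1(M)\cdots W\,h_k(M).$$
The scalar functions and the measure will not depend on $M$.

Split each factor as $h(M)=h(0)I+(h(M)-h(0)I)$. By (5), the second summand will be a multiple of a flat matrix. Choosing the identity in every position gives $G_k^0=c_kW^k$ for a scalar $c_k$. The expansion also applies to $M=0$, and $g(x)=x$ near zero. Hence $c_1=1$ and $c_k=0$ for $2\le k\le\ell$. So $F_k=G_k^0-G_k^M$ has the required form. It remains to give the expansions and to bound the masses and remainders.

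**Case L.** Here $g(x)=(|x+1|-|x-1|)/2$. The identity $|y|=\frac2\pi\int_0^\infty\frac{y^2}{y^2+t^2}\,dt$ gives
$$g(x)=\frac1{\pi\mathrm i}\int_0^\infty t\,\big(r_t(x)-r_{-t}(x)\big)\,dt,\qquad r_t(x)=\frac1{(x-1-\mathrm it)(x+1-\mathrm it)}.$$
Put $d=(t^2+1/4)^{1/2}$, and let $h(x)=(x\pm1\pm\mathrm it)^{-1}$. By the gap condition, for $x$ in the spectrum of $M$,
$$|h(x)|,\ |h(0)|\le1/d,\qquad|h(x)-h(0)|\le\min(2/d,\ |x|/d^2)\le(2/d)\varphi(x).$$
Each resolvent $h(M)$ is thus a mixture of the identity and a flat matrix, of mass at most $3/d$.

Expand the two resolvents in $r_{\pm t}(M+W)$ in Neumann series. The part of degree $k$ consists of $k+1$ products, each containing $k+2$ resolvents of $M$. For $k\ge1$ we have $\int_0^\infty t\,d^{-k-2}\,dt=2^k/k$. So $G_k^M$ has mass at most $C^k$ and norm at most $2(2\|W\|)^k$. Summing the norm bound over $k>\ell$ bounds the remainder.

**Case S.** Write $g(x)=\lambda g_1(x/\lambda)$. Then $g_1'(x)=\mathbb P(|x|<1+\omega)=\mathbb P(|x-\omega|<1)$. With $\operatorname{sinc}y=\sin y/y$, Fourier inversion gives
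$$g_1(x)=\int_{\mathbb R}\psi(s)\frac{e^{\mathrm isx}-1}{\mathrm is}\,ds,\qquad\psi(s)=\frac{\sin s}{\pi s}\prod_{j\ge1}\operatorname{sinc}\Big(\frac s{20j^{5/4}}\Big).$$
For $|s|>1$, bound the first $j+1$ factors of the product using $|\operatorname{sinc}y|\le1/|y|$. This gives
$$I_j:=\int|\psi(s)|\,|s|^j\,ds\le C^{j+1}(j+1)^{5(j+1)/4}\qquad(j\ge0).$$

By Duhamel's formula, the term of degree $k$ is
$$\lambda^{1-k}\int\psi(s)(\mathrm is)^{k-1}\int e^{\mathrm ist_0M/\lambda}\,W\cdots W\,e^{\mathrm ist_kM/\lambda}\,dt\,ds.$$
The inner integral is over the simplex $t_j\ge0$, $t_0+\dots+t_k=1$, of volume $1/k!$. The remainder has the same form, with $k=\ell+1$ and one copy of $M$ replaced by $M+W$.

We have $|e^{\mathrm istx/\lambda}-1|\le(2+|s|t)\varphi(x)$. Splitting the exponentials therefore costs mass at most
$$\prod_{j=0}^k(3+|s|t_j)\le\Big(3+\frac{|s|}{k+1}\Big)^{k+1}\le6^{k+1}\big(1+(|s|/k)^{k+1}\big).$$
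The mass of $G_k^M$ is thus at most
$$\frac{\lambda^{1-k}\,6^{k+1}}{k!}\big(I_{k-1}+k^{-k-1}I_{2k}\big)\le C^k\lambda^{1-k}k^{k/2}.$$
Since $\lambda=\sqrt\ell$, this is at most $C^k$ for $k\le\ell+1$. The exponentials are unitary, so the same estimate with $k=\ell+1$ bounds the remainder. ∎

## 5. Proof of Proposition 4

### 5.1 An approximate solution

We solve (4) order by order. Put $W_1=N+\xi\circ g(M)$. For $1\le m<\ell$ put
$$H_m=\sum_{k=1}^m\ \sum_{\substack{m_1+\dots+m_k=m\\m_j\ge1}}F_k(W_{m_1},\dots,W_{m_k}),\qquad W_{m+1}=-\xi\circ H_m.$$
By Lemma 8(b), $H_m$ is the coefficient of $t^m$ in the expansion of $f(M+\sum_{j\le m}t^jW_j)$ at $t=0$. By induction, all these matrices are real and symmetric.

By (3) and (5), $g(M)/\lambda$ is flat. Since $\lambda\le\sqrt\ell$, the matrix $W_1$ is a mixture of trees of weight 1, of mass at most 2. This is where boosted leaves are used. Inductively, $H_m$ is a mixture of anchored chains of weight $m$, and $W_m$ is a mixture of trees of weight $m$.

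Their masses are at most $C^m$. To see this, let $w_m$ be the mass bound for $W_m$ given by the recursion, so that $w_{m+1}$ also bounds the mass of $H_m$. With $t=1/(6C_0)$ and $S_m=\sum_{j\le m}w_jt^j$, we have
$$S_{m+1}\le t\Big(2+\sum_{k\ge1}(C_0S_m)^k\Big).$$
Induction gives $S_m\le3t$, and hence $w_m\le t^{-m}$.

We also need $X_{0,0}=\Phi$ and
$$X_{a,m}=\sum_{m_1+\dots+m_a=m}W_{m_1}\cdots W_{m_a}\Phi\qquad(1\le a\le m\le\ell).$$
These are real mixtures of anchored chains of weight $m$, of mass at most $C^m$.

Apply Corollary 7 to these $O(\ell^2)$ matrices. With probability at least $1-n^{-10}$, the following bounds all hold with $\theta=C\eta$:
$$\|W_m\|\le\theta^m,\qquad\|H_m\|_{\max}\le\theta^m\nu\ell,\qquad\|X_{a,m}\|\le\theta^m,\tag{10}$$
$$|\langle\mathcal B_{X_{a,m}}z,\ \xi\circ\mathcal B_{X_{a,m}}z\rangle|\le\theta^{2m+1}\|z\|^2\quad\text{for all }z.\tag{11}$$
The rest of the proof is deterministic on this event. We take $\theta$ sufficiently small.

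Let $\tilde W=\sum_{m=1}^\ell W_m$ and $\tilde X=f(M+\tilde W)$. Then $\|\tilde W\|\le2\theta\le1/10$. Insert $\tilde W$ in Lemma 8 and collect the terms by weight. An integer $m$ has at most $2^m$ compositions, so
$$\tilde X-M=-g(M)+\sum_{m=1}^{\ell-1}H_m+R,\qquad\|R\|\le\sum_{m\ge\ell}(2C_0\theta)^m+(2C_0\theta)^{\ell+1}\le n^{-20}.\tag{12}$$
By the recursion, and since $|\xi_{ij}|\le1/p\le n$,
$$\|\tilde W-N+\xi\circ(\tilde X-M)\|_F=\|\xi\circ R\|_F\le n^{-18}.\tag{13}$$

### 5.2 Injectivity on the data-dependent tangent space

Define the seminorm $\|A\|_\Omega^2=\sum_{i,j}(1+\xi_{ij})A_{ij}^2$. It satisfies $\|A\|_\Omega\le\sqrt n\,\|A\|_F$.

**Lemma 9.** *Let $W$ be real symmetric with $\|W-\tilde W\|\le n^{-10}$. Let $\Pi$ be the spectral projection of $M+W$ for the eigenvalues of modulus greater than $\lambda/2$, and let $\Pi^\perp=I-\Pi$. Every real symmetric $\Delta$ with $\Pi^\perp\Delta\Pi^\perp=0$ satisfies $\|\Delta\|_F\le2\|\Delta\|_\Omega$.*

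*Proof.* We may assume that $\Pi\ne0$ and $\|\Delta\|_F=1$. Write $\Pi=QQ^T$, where $Q$ has orthonormal columns and $(M+W)Q=Q\Lambda$ with $\Lambda$ diagonal. Then $\|\Lambda^{-1}\|\le2/\lambda\le2$, $\|W\|\le1/8$, and
$$Q=MQ\Lambda^{-1}+WQ\Lambda^{-1}.\tag{14}$$
In particular, $\|MQ\Lambda^{-1}\|\le2$.

Let $h(x)=\operatorname{sign}(x)\max(|x|,\lambda)$. Then $x=\varphi(x)h(x)$ and $h(x)^2\le x^2+\lambda^2$. So $MQ\Lambda^{-1}=\Phi B$, where $B=h(M)Q\Lambda^{-1}$ has norm at most 3. Iterating (14) gives
$$Q=\sum_{a\ge0}W^a\Phi B\Lambda^{-a}=\Phi B+\sum_{1\le a\le m\le\ell}X_{a,m}B\Lambda^{-a}+Q'.\tag{15}$$
The error $Q'$ comes from replacing $W$ by $\tilde W$ and discarding the weights above $\ell$. Thus
$$\|Q'\|\le3n^{-10}\sum_{a\ge1}a\,2^a8^{1-a}+3\sum_{m>\ell}(4\theta)^m\le Cn^{-10}.$$

We have $\Delta=QA^T+AQ^T$, where $A=(I-\Pi/2)\Delta Q$ satisfies $\|A\|_F\le1$. Substitute (15) for $Q$ in this formula, keeping $A$ fixed.

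- The first term gives $\Delta_0=\mathcal B_\Phi z_0$ with $\|z_0\|^2\le18$.
- The term indexed by $(a,m)$ gives $\mathcal B_{X_{a,m}}z$ with $\|z\|\le5\cdot2^m$. By (10) and (11), its Frobenius norm and its $\Omega$-seminorm are at most $2\theta^m\|z\|$.
- The term $Q'$ contributes at most $Cn^{-9}\le C\theta$ in both.

Summing, $\Delta-\Delta_0$ has Frobenius norm and $\Omega$-seminorm at most $C\theta$. By (11) with $m=0$, we have $\|\Delta_0\|_\Omega^2\ge\|\Delta_0\|_F^2-18\theta$. Hence $\|\Delta\|_\Omega\ge1-C\theta\ge1/2$. ∎

### 5.3 From the approximate solution to the minimizer

**Lemma 10.** *Let $W$ be as in Lemma 9. Put $X=f(M+W)$ and $D=W-N+\xi\circ(X-M)$. If $\|D\|_F\le n^{-18}$, then every minimizer $\hat X$ satisfies $\|\hat X-X\|_F\le16\|D\|_F$.*

*Proof.* Put $\hat A=M+\hat W$, $A=M+W$ and $\Delta=\hat X-X$. By (4) and the definition of $D$,
$$g(\hat A)-g(A)=-\Delta-\xi\circ\Delta-D.$$
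Taking the inner product with $\Delta=f(\hat A)-f(A)$ gives
$$\|\Delta\|_\Omega^2+\langle g(\hat A)-g(A),\,f(\hat A)-f(A)\rangle\le\|D\|_F\|\Delta\|_F.\tag{16}$$

Let $(\alpha_i,x_i)$ and $(\beta_j,y_j)$ be complete orthonormal systems of eigenpairs of $\hat A$ and $A$. The inner product in (16) equals
$$\sum_{i,j}\big(g(\alpha_i)-g(\beta_j)\big)\big(f(\alpha_i)-f(\beta_j)\big)\langle x_i,y_j\rangle^2.$$
All terms are nonnegative, because $f$ and $g$ are nondecreasing. By (3), a term with $|\beta_j|\le\lambda/2$ is at least $\frac\lambda4|f(\alpha_i)|\langle x_i,y_j\rangle^2$. So the sum is at least
$$\frac14\sum_i|f(\alpha_i)|\,\|\Pi^\perp x_i\|^2\ge\frac14\|\Pi^\perp\hat X\Pi^\perp\|_F=\frac14\|\Delta_\perp\|_F,$$
where $\Delta_\perp=\Pi^\perp\Delta\Pi^\perp$. The last equality uses $\Pi^\perp X=0$.

Write $d=\|D\|_F$ and $y=\|\Delta\|_F$. Then (16) gives $\|\Delta\|_\Omega\le\sqrt{dy}$ and $\|\Delta_\perp\|_F\le4dy$. Lemma 9 applies to $\Delta-\Delta_\perp$, so
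$$y\le2\|\Delta-\Delta_\perp\|_\Omega+\|\Delta_\perp\|_F\le2\sqrt{dy}+12\sqrt n\,dy.$$
Since $12\sqrt n\,d\le1/2$, it follows that $y\le16d$. ∎

We now finish the proof of Proposition 4. Apply Lemma 10 with $W=\tilde W$, using (13). Every minimizer satisfies $\|\hat X-\tilde X\|_F\le16n^{-18}$. By (4) and (13),
$$\|\hat W-\tilde W\|\le n\|\hat X-\tilde X\|_F+n^{-18}\le n^{-10}.$$
In particular $\|\hat W\|\le1/4$.

Lemma 10 therefore also applies with $W=\hat W$, for which $D=0$. This proves that the minimizer is unique.

Finally, (10), (12) and the flatness of $g(M)/\lambda$ give
$$\|\hat X-M\|_{\max}\le\lambda\nu+2\theta\nu\ell+17n^{-18}\le3\nu\ell.$$
This proves Proposition 4, and with it Theorems 1 and 3. ∎

## 6. The matching lower bound

The following standard argument of Assouad type shows that the rates are optimal on the incoherent class, even when the signal is strong.

**Proposition 11.** *Let the noise be $N(0,\sigma^2)$ with $\sigma>0$. Let $1\le r\le\min(n_1,n_2)$ and $s_*>0$. For every estimator $\hat M$ there is a 3-incoherent matrix $M$ of rank $r$, with $s_r\ge s_*$, such that with probability at least $1/7$,*
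$$\|\hat M-M\|_{S_q}\ge\tfrac18\,\sigma r^{1/q}\sqrt{n/p}\qquad\text{for all }2\le q\le\infty.$$

*Proof.* Assume $n_1\ge n_2$. Let the columns of $U\in\mathbb R^{n_1\times r}$ and $V\in\mathbb R^{n_2\times r}$ be normalized indicators of disjoint sets, of sizes $\lfloor n_1/r\rfloor$ and $\lfloor n_2/r\rfloor$ respectively. Then $UV^T$ is 2-incoherent. Put $a=\sigma/(2\sqrt p)$ and
$$M_\varepsilon=(tU+a\varepsilon)V^T,\qquad\varepsilon\in\{\pm1\}^{n_1\times r}.$$
For $t$ large, all these matrices are 3-incoherent of rank $r$, with $s_r\ge s_*$.

If two sign patterns differ in one entry, the Kullback–Leibler divergence between the laws of the data is $p(2a)^2/(2\sigma^2)=1/2$. By Pinsker's inequality, their total variation distance is at most $1/2$. So for uniformly random $\varepsilon$, any guess of a given sign is wrong with probability at least $1/4$.

Guess $\varepsilon$ by the signs of $\hat MV-tU$. The expected fraction of errors is at least $1/4$, so that fraction is at least $1/8$ with probability at least $1/7$. The same then holds for some fixed $\varepsilon$. On this event, $\|(\hat M-M_\varepsilon)V\|_F^2\ge a^2n_1r/8$. Since this matrix has rank at most $r$,
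$$\|\hat M-M_\varepsilon\|_{S_q}\ge r^{1/q-1/2}\|(\hat M-M_\varepsilon)V\|_F\ge\tfrac18\,\sigma r^{1/q}\sqrt{n/p}.\qquad∎$$
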